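\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\bd}{\partial}
\newcommand{\cg}{\mathcal{C}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\oh}{\mathrm{OH}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ed}{{\hfill $\blacksquare$}}
\newcommand{\itm}[1]{\par\smallskip\noindent{\bf (#1)}}
\newcommand{\bu}{\par\smallskip\noindent$\bullet$\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Recognizing surface braids up to conjugacy]{Recognizing surface braids up to conjugacy\\ in polynomial time}
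\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact orientable surface and every fixed number of strands,
 we solve the conjugacy problem in the surface braid group
 in time polynomial in the length of the given words.
The algorithm lists the hull of a short orbit of each braid
 in a mapping class group and compares the conjugates read off from the two hulls.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and summary}
\noindent
\smallskip

The conjugacy problem for the braid group $B_n(S)$ of a surface $S$
 has so far been treated only in special cases.
Garside \cite{Gar} solved it for the disk, and his method extends to the annulus.
Calvez and Wiest \cite{CW} found a polynomial solution for 4 strands in the disk.
Bellingeri and Godelle \cite{BG} took up the problem for general surfaces
 and solved it for 2 strands on the torus.
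We know of no solution in the literature for general $S$ and $n$, of any complexity.
The word problem is much better understood, see Gonz\'alez-Meneses and Silvero \cite{GS}.
\smallskip

Apart from four exceptional surfaces, $B_n(S)$ is a normal subgroup
 of a mapping class group, usually of infinite index.
In the larger group conjugacy is decidable by Hemion \cite{Hem},
 and in exponential time by Tao \cite{Tao}.
Nielsen--Thurston data can be computed in polynomial time by Bell, Webb \cite{BW}
 and Margalit, Strenner, Taylor, Yurtta\c{s} \cite{MSTY}.
Polynomial conjugacy tests for mapping class groups have been announced
 in connection with these works; we do not use them.
Such a test does not answer our question, since the conjugating element must be a braid.
In general, solvability of the conjugacy problem is not inherited even
 by subgroups of index 2, see Collins and Miller \cite{CM}.
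\smallskip

We prove that \emph{for every compact orientable surface $S$ and every $n$,
 conjugacy in $B_n(S)$ is decidable in polynomial time}, see Theorem~\ref{thm:Polynomial}.
To a braid we attach a set of polynomially many mapping classes, its \emph{orbit hull},
 which plays the part of Garside's summit set.
Theorem~\ref{thm:Criterion} expresses conjugacy of two braids through their orbit hulls.
\smallskip

Hulls were introduced by Behrstock, Kleiner, Minsky, Mosher \cite{BKMM},
 and their polynomial size is due to Behrstock and Minsky \cite{BM}.
It is also a familiar idea to study conjugacy in a normal subgroup
 through the images of centralizers in the quotient, see Bridson and Miller \cite{BrM}.
We add three steps.
A hull can be listed using a local test (Section~\ref{sect:Listing}).
The orbit hulls of conjugate elements produce a common conjugate (Section~\ref{sect:Common}).
The centralizer of a braid has an easily recognized image
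 when the strands are forgotten (Section~\ref{sect:Forgetting}).

\subsection{Basic definitions of surface braids}
\noindent
\smallskip

Fix a compact connected oriented surface $S$ and an integer $n\geq 1$.
We view the interior $S^\circ$ as a closed surface with finitely many punctures, possibly none.
Choose a set $P\subset S^\circ$ of $n$ points and put $\Si=S^\circ-P$.
For a surface $W$ of genus $g$ with $p$ punctures, set $\xi(W)=3g-3+p$.
Let $\Mod(W)$ be the group of its orientation preserving mapping classes,
 and let $\PMod(W)$ be the subgroup fixing every puncture.

\begin{definition}
\label{def:Braids}
The \emph{braid group} $B_n(S)$ is the fundamental group of the space
 of $n$-point subsets of $S^\circ$, based at $P$.
A braid is \emph{pure} if it does not permute $P$.
Let $\Ga\subset\Mod(\Si)$ be the finite index subgroup fixing
 every puncture of $S^\circ$, and put $Q=\PMod(S^\circ)$.
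Filling in $P$ gives the \emph{forgetful} homomorphism $\ph:\Ga\to Q$.
\ed
\end{definition}

Dragging $P$ along a braid gives a homomorphism $\kappa$ and
 the Birman exact sequence
$$1\longrightarrow Z\longrightarrow B_n(S)\stackrel{\kappa}{\longrightarrow}\Ga
 \stackrel{\ph}{\longrightarrow}Q\longrightarrow 1,$$
see \cite[Section~9.1]{FM}.
The subgroup $Z$ is the image of $\pi_1(\mathrm{Homeo}_0(S^\circ))$.
It is central, and it is trivial if $\chi(S)<0$.
We fix finite generating sets of all these groups and denote word length in $\Ga$ by $|x|$.
The maps $\kappa,\ph$ increase the length of a word by at most a constant factor.
The word problems in $\Ga$ and $Q$ are solvable in quadratic time by Mosher \cite{Mos}.
The centralizer of $f$ in $\Ga$ is denoted by $C(f)$.
\smallskip

The case $n=1$, $\chi(S)<0$ already shows the difference between $\Ga$ and $B_n(S)$.
All non-separating simple loops in $B_1(S)=\pi_1(S)$ become conjugate in $\Ga$,
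 while two of them are conjugate as braids only if they are freely homotopic.

\subsection{Orbit hulls of braids}
\noindent
\smallskip

We use the language of Masur and Minsky \cite{MM2}.
Let $\xi(W)\geq 1$.
A \emph{curve} in $W$ is an isotopy class of simple closed curves that bound
 neither a disk nor a once punctured disk.
A \emph{multicurve} is a possibly empty set of distinct disjoint curves.
A \emph{domain} is either an essential connected subsurface $Y\subseteq W$
 with $\xi(Y)\geq 1$ or an annulus around a curve.
Each domain has a curve graph $\cg(Y)$.
A curve \emph{cuts} $Y$ if it cannot be isotoped off $Y$;
 it then has a projection $\pi_Y$ to $\cg(Y)$.
\smallskip

A \emph{marking} means a complete clean marking, which consists of
 a pants decomposition (the \emph{base}) and a transversal curve for each base curve.
Markings are the vertices of a connected locally finite graph, on which
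 $\Mod(W)$ acts with finite stabilizers and finitely many orbits.
We write $d_Y(a,b)$ for the diameter of $\pi_Y(a)\cup\pi_Y(b)$.
Fix a marking $\mu$ of $\Si$, and let an element $x\in\Ga$ stand for
 the marking $x\mu$ whenever it is projected.

\begin{definition}
\label{def:Hull}
For a finite set $A$ of markings, let $[A]_Y$ be the union of all geodesics
 in $\cg(Y)$ with endpoints in $\pi_Y(A)$.
Let $\dist_Y(\nu,A)$ be the distance from $\pi_Y(\nu)$ to $[A]_Y$.
A marking $\nu$ lies in the \emph{$K$-hull} of $A$ if
 $\dist_Y(\nu,A)\leq K$ for all domains $Y$.
The set of all $x\in\Ga$ lying in the $K$-hull of $A$ is denoted by $H_K(A)$.
The \emph{orbit hull} of $f\in\Ga$ with parameters $K,N$ is
 $\oh(f)=H_K(\{f^i:|i|\leq N\})$.
\ed
\end{definition}

\begin{theorem}
\label{thm:Criterion}
Let $\xi(\Si)\geq 2$.
There are parameters $K,N$, finitely generated subgroups
 $G_1,\dots,G_s\subset\PMod(\Si)$ and subgroups $\La_i\subset\ph(G_i)$
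 with the following properties.
Membership in each $\La_i\subset Q$ is decidable in polynomial time.
Two elements $f,f'\in\ker\ph$ are conjugate in $\ker\ph$ if and only if
 there are $x\in\oh(f)$, $y\in\oh(f')$ and $i$ such that
$$x^{-1}fx=y^{-1}f'y,\qquad G_i\subset C(x^{-1}fx),\qquad \ph(x^{-1}y)\in\La_i.
\eqno(*)$$
\end{theorem}

\begin{theorem}
\label{thm:Polynomial}
Let $S$ be a compact connected orientable surface and $n\geq 1$.
There is an algorithm that decides whether two braids $\al,\be\in B_n(S)$,
 given by words of length at most $l$, are conjugate in $B_n(S)$,
 and whose running time is polynomial in $l$.
The same holds for the pure braid group of $S$.
\end{theorem}

The algorithm and the degree of the polynomial depend on $S$ and $n$.
We do not make the constants explicit, and we do not bound
 the length of a conjugating braid.

\section{Studying mapping classes in terms of their projections}
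\label{sect:Projections}

Until Section~\ref{sect:Recognizing} we assume that $\xi(\Si)\geq 2$.
A quantity is called \emph{bounded}, or written as $O(1)$, if it has a bound
 depending only on $S$, $n$ and the parameters fixed in the statement being proved.
In particular, such a bound never depends on the mapping classes or markings in question.

\subsection{Known properties of projections}
\noindent
\smallskip

Two domains \emph{overlap} if the boundary of each one cuts the other.

\begin{theorem}
\label{thm:Known}
There is a constant $E$ such that the following statements hold in
 every non-annular domain $W\subseteq\Si$, viewed as a punctured surface.

\itm{a} {\rm(\cite[Theorem~1.1]{MM1}, \cite[Section~2]{MM2})}
Each $\cg(Y)$ is $E$-hyperbolic.
A multicurve, a marking and a pair of adjacent markings all have projections of diameter at most $E$.
If $Y$ is the annulus around $\ga$, then the orbits of the Dehn twist $T_\ga$
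 are $E$-dense in $\cg(Y)$, and $T_\ga^k$ moves each point
 a distance between $|k|-E$ and $|k|+E$.

\itm{b} {\rm(\cite[Theorem~6.12]{MM2})}
For markings $\nu,\nu'$, only finitely many $Y$ have $d_Y(\nu,\nu')>E$.
For each $K$ there is $\rho$ such that markings with $d_Y(\nu,\nu')\leq K$
 for all $Y$ are at distance at most $\rho$.

\itm{c} {\rm(\cite[Theorem~3.1]{MM2})}
If $U$ is a proper domain of $Y$ and $d_U(\nu,\nu')>E$, then every geodesic
 from $\pi_Y(\nu)$ to $\pi_Y(\nu')$ passes within $E$ of $\pi_Y(\bd U)$.

\itm{d} {\rm(\cite[Theorem~4.3]{Beh})}
If $U,Y$ overlap, then every marking $\nu$ satisfies
 $d_U(\nu,\bd Y)\leq E$ or $d_Y(\nu,\bd U)\leq E$.

\itm{e} {\rm(\cite{MM2}, \cite[Theorem~4.4]{BHS})}
Any markings $\nu,\nu'$ are joined by a path lying in the $E$-hull of $\{\nu,\nu'\}$.

\itm{f} {\rm(\cite[Proposition~4.6]{MM1})}
A pseudo-Anosov class has stable translation length at least $1/E$ on $\cg(W)$.

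\itm{g} {\rm(\cite[Sections~2 and 3]{BKMM})}
For a marking $\om$ and a non-annular domain $U$, there is a marking $\om_U$ of $U$
 with $d_Y(\om,\om_U)\leq E$ for all domains $Y$ of $U$.
Conversely, let $R$ be a multicurve.
Choose a marking $\nu_U$ of each component $U$ of $W-R$ with $\xi(U)\geq 1$,
 and a curve $c_\ga$ crossing each $\ga\in R$.
Then some marking $\nu$ has $R$ in its base and satisfies
 $d_Y(\nu,\nu_U)\leq E$ for all domains $Y$ of each $U$, and
 $d_Y(\nu,c_\ga)\leq E$ for the annulus $Y$ around each $\ga$.

\itm{h} {\rm(\cite[Proposition~5.2]{BKMM}, \cite[Sections~5 and 6]{BHS})}
For a finite set $A$ of markings, each marking $\nu$ has a \emph{gate} $\nu'$ for $A$.
This means that, for every $Y$, the projection $\pi_Y(\nu')$ is within $E$ of
 a point of $[A]_Y$ nearest to $\pi_Y(\nu)$.

\itm{i} {\rm(\cite[Section~4]{BM})}
The $E$-hull of two markings at distance $l\geq 1$ contains $O(l^{\xi(W)})$ markings.
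\end{theorem}

The map $x\mapsto x\mu$ is a quasi-isometry.
So, after enlarging $E$, we may use (a), (b), (e), (h), (i)
 with the Cayley graph of $\Ga$ in place of the graph of markings of $\Si$.
By hyperbolicity the sets $[A]_Y$ are uniformly quasiconvex.
Hence the nearest point projections to them are
 coarsely well-defined and coarsely Lipschitz, with bounded constants.

\subsection{Computing distances between projections}
\noindent
\smallskip

The main algorithmic result that we quote is due to Bell and Webb \cite{BW}.
On a fixed punctured surface with $\xi\geq 2$, a geodesic of the curve graph between
 two curves can be found in time polynomial in the bit size of their normal coordinates.
For $\xi=1$ the curve graph is the Farey graph, where continued fractions do the same job.

\begin{lemma}
\label{lem:Computing}
There is a constant $c=c(\Si)$ with the following property.
For each fixed domain $Y$, given words for $x\in\Ga$ and for the elements
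 of a finite set $A\subset\Ga$, the number $\dist_{xY}(x,A)$ can be computed
 with error at most $c$ in polynomial time.
\end{lemma}
\begin{proof}
We have $\dist_{xY}(x,A)=\dist_Y(1,x^{-1}A)$.
By hyperbolicity, this differs by a bounded amount from the minimum of
$$\tfrac12\big(d_Y(1,a)+d_Y(1,b)-d_Y(a,b)\big)\quad\mbox{over }a,b\in x^{-1}A.$$
So it suffices to compute $d_Y(a,b)$ with bounded error.
There are finitely many $\Ga$-orbits of domains and $d_{zY}(a,b)=d_Y(z^{-1}a,z^{-1}b)$.
Hence we need only one domain from each orbit, and the error will not depend on $Y$.
\smallskip

Take Dehn--Thurston coordinates for a pants decomposition containing $\bd Y$.
Each generator of $\Ga$ acts on them by a fixed piecewise linear formula, see \cite{PH}.
So the coordinates of the curves of $a\mu$ can be computed in polynomial time,
 and their bit size is linear in the length of the word $a$.
They show which of these curves cut $Y$; choose one that does.
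\smallskip

If $Y$ is an annulus, divide the twist coordinate of this curve at the core of $Y$
 by its intersection number with the core.
The quotient gives the position of $\pi_Y(a)$ in the quasi-line $\cg(Y)$ with bounded error.
\smallskip

If $Y$ is not an annulus, the coordinates describe the intersection of our curve with $Y$,
 which is the curve itself or a system of essential arcs.
In the second case extract one arc by the algorithm of Agol, Hass, Thurston \cite{AHT}.
The boundary of a regular neighbourhood of the union of this arc with $\bd Y$
 contains a curve of $Y$, which lies in $\pi_Y(a)$.
Its normal coordinates in a fixed ideal triangulation of $Y$ are found in polynomial time
 by the standard algorithms for curves given in binary, see \cite[Section~1.2]{BW} and \cite{Lac}.
Do the same for $b$, and compute the distance in $\cg(Y)$ between the two resulting curves.
The theorem of Bell and Webb applies, since $Y$ has a puncture even if $Y=\Si$.
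\end{proof}

\section{Listing a hull in polynomial time}
\label{sect:Listing}

\subsection{A hull has polynomially many points}

\begin{lemma}
\label{lem:Size}
Fix $K$ and $r$.
If $A=\{a_0,\dots,a_r\}\subset\Ga$ and all $|a_j|\leq l$, where $l,r\geq 1$,
 then $H_K(A)$ has $O(l^{r\xi(\Si)})$ elements.
\end{lemma}
\begin{proof}
To $x\in H_K(A)$ assign gates $x_1,\dots,x_r$ of $x$ for the pairs $\{a_0,a_j\}$.
By Theorem~\ref{thm:Known}i there are $O(l^{r\xi(\Si)})$ possible sequences of gates.
\smallskip

Suppose that $x,x'\in H_K(A)$ have the same sequence, and take any domain $Y$.
Since triangles are thin, $\pi_Y(x)$ is at a bounded distance from $[\{a_0,a_j\}]_Y$ for some $j$.
So it is at a bounded distance from $\pi_Y(x_j)$, and therefore from a point
 of $[\{a_0,a_j\}]_Y$ nearest to $\pi_Y(x')$.
A geodesic from $\pi_Y(x')$ to $\pi_Y(a_0)$ passes close to such a point.
Hence
$$d_Y(a_0,x')\geq d_Y(a_0,x)+d_Y(x,x')-O(1).$$
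Adding the same inequality with $x,x'$ exchanged, we get $d_Y(x,x')=O(1)$.
By Theorem~\ref{thm:Known}b the length $|x^{-1}x'|$ is bounded.
So each sequence of gates comes from boundedly many elements.
\end{proof}

\subsection{A hull can be recognized locally}
\noindent
\smallskip

Definition~\ref{def:Hull} imposes infinitely many conditions on $x$.
The next lemma shows that it is enough to check boundedly many of them,
 in the $x$-translates of some fixed domains.

\begin{lemma}
\label{lem:Local}
For every $K$ there are a finite set $\mathcal Y$ of domains and a constant $K'$
 with the following property.
If $A\subset\Ga$ is finite, $x\in\Ga$ and $\dist_{xY}(x,A)\leq K$
 for all $Y\in\mathcal Y$, then $x\in H_{K'}(A)$.
\end{lemma}
\begin{proof}
Let $y$ be a gate of $x$ for $A$.
Join $x$ to $y$ by a path from Theorem~\ref{thm:Known}e.
For every vertex $z$ of this path and every domain $U$ we have
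$$d_U(x,z)\leq d_U(x,y)+O(E)\leq\dist_U(x,A)+E_1,\eqno(1)$$
 where $E_1\geq E$ depends only on $E$.
By Theorem~\ref{thm:Known}b there is an integer $\rho$ such that every $w\in\Ga$ with $|w|>\rho$
 has $d_Y(1,w)>K+E_1$ for some $Y$.
Let $\mathcal Y$ consist of all domains $Y$ such that $d_Y(1,w)>K+E_1$
 for some $w$ of length $\rho+1$.
This set is finite, again by Theorem~\ref{thm:Known}b.
\smallskip

If $|x^{-1}y|>\rho$, our path has a vertex $z$ with $|x^{-1}z|=\rho+1$.
Then $d_{xY}(x,z)>K+E_1$ for some $Y\in\mathcal Y$, and (1) contradicts the hypothesis.
So $x$ is within $\rho$ of the element $y\in H_E(A)$.
Projections are coarsely Lipschitz, which gives $K'$.
\end{proof}

\begin{proposition}
\label{prop:Listing}
Fix $K$ and $r$.
Given words of length at most $l$ for the elements of $A=\{a_0,\dots,a_r\}\subset\Ga$,
 one can compute in time polynomial in $l$ a list of words
 in which every element of $H_K(A)$ is represented.
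\end{proposition}
\begin{proof}
Join $a_0$ to $x\in H_K(A)$ by a path from Theorem~\ref{thm:Known}e.
By quasiconvexity of the sets $[A]_Y$, this path lies in $H_{K_1}(A)$,
 where $K_1$ depends only on $K$ and $E$.
Take $c$ from Lemma~\ref{lem:Computing}, and let $\mathcal Y,K'$ be
 given by Lemma~\ref{lem:Local} for the constant $K_1+2c$.
\smallskip

Say that a word $x$ is \emph{accepted} if the computed value of $\dist_{xY}(x,A)$
 is at most $K_1+c$ for all $Y\in\mathcal Y$.
All words representing elements of $H_{K_1}(A)$ are accepted,
 and all accepted words represent elements of $H_{K'}(A)$.
\smallskip

Start a list with $a_0$.
Multiply each listed word on the right by each generator and its inverse.
Add the product to the list if it is accepted and represents a new element of $\Ga$.
Continue until no listed word is left unprocessed.
By the first paragraph, the final list covers $H_K(A)$.
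It has at most $\#H_{K'}(A)$ words, each of length at most $l+\#H_{K'}(A)$.
These numbers are polynomial in $l$ by Lemma~\ref{lem:Size},
 and each test takes polynomial time.
\end{proof}

\section{Finding a common conjugate in two orbit hulls}
\label{sect:Common}

\subsection{A mapping class splits into periodic and pseudo-Anosov pieces}
\label{subs:Pieces}
\noindent
\smallskip

We recall some standard facts from \cite{BLM}, \cite{FM}, \cite{Iva}.
The \emph{pieces} of a multicurve $R$ are the components of its complement,
 viewed as punctured surfaces.
The group $\PMod(W)$ of a piece is generated by finitely many Dehn twists.
Let $\Ga_R$ be the group of classes that fix all punctures,
 all curves of $R$ and their sides.
Restriction to the pieces gives a central extension
$$1\longrightarrow\Z^R\longrightarrow\Ga_R\longrightarrow
 \prod_W\PMod(W)\longrightarrow 1,\eqno(2)$$
 where $\Z^R$ has the twists $T_\ga$, $\ga\in R$, as a basis.
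\smallskip

A class has \emph{level 3} if it fixes all punctures and
 acts trivially on the first homology with coefficients in $\Z/3$.
We shall use \emph{Ivanov's theorem} \cite[Chapter~1]{Iva} on both $\Si$ and $S^\circ$.
It says that a class of level 3 preserving a multicurve
 fixes all its curves, their sides and all its pieces, and that
 its restriction to each piece is trivial or has infinite order.
\smallskip

Fix a normal subgroup $\Ga_0\subset\Ga$ of finite index $m$ consisting of classes of level 3.
In this section the bounds may depend on $\Ga_0$.
Each $f\in\Ga$ has a \emph{canonical reduction system} $R=R(f)$.
This multicurve satisfies $R(xfx^{-1})=xR(f)$, so it is preserved by $C(f)$.
The power $F=f^m$ lies in $\Ga_0\cap\Ga_R$, and its restriction to a piece $W$
 is trivial or pseudo-Anosov.
Accordingly, we call $W$ \emph{periodic} or \emph{pseudo-Anosov}.
If $\ga\in R$ borders no pseudo-Anosov piece, then there is $k\neq 0$ such that
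 $F$ acts as $T_\ga^k$ on the curves that cross $\ga$ and miss the rest of $R$.
\smallskip

If the $f$-orbit of a piece $W$ has length $r$, then
 $e=f^r|_W\in\Mod(W)$ is the \emph{return map} of $W$.
Note that $r$ divides $m$.

\begin{lemma}
\label{lem:Extending}
Let $W$ be a piece of $R=R(f)$ with return map $e$, and let $u\in\PMod(W)$.
Suppose that either $W$ is periodic and $u$ commutes with $e$, or
 $W$ is pseudo-Anosov and $u$ is a power of $F|_W$.
Then some element of $C(f)\cap\Ga_R$ restricts to $u$ on $W$ and
 to the identity on all pieces outside the $f$-orbit of $W$.
\end{lemma}
\begin{proof}
Let $\psi$ be the conjugation of $\Ga_R$ by $f$.
Choose $v\in\Ga_R$ restricting to $f^juf^{-j}$ on $f^jW$ for $0\leq j<r$,
 and to the identity on the other pieces.
Since $u$ commutes with $e$, the classes $v$ and $\psi(v)$ have the same restrictions.
So $\psi(v)=vt$ for some $t\in\Z^R$.
\smallskip

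Up to central factors from $\Z^R$, both $F$ and $v$ are products of classes supported in single pieces.
On each piece either one of the two restrictions is trivial,
 or the restriction of $v$ is a power of that of $F$.
Hence $F$ commutes with $v$, and
$$v=\psi^m(v)=v\,t\,\psi(t)\cdots\psi^{m-1}(t).$$
The automorphism $\psi$ permutes the basis of $\Z^R$.
So the coordinates of $t$ add up to zero along each $f$-orbit in $R$.
It follows that $t=s\,\psi(s)^{-1}$ for some $s\in\Z^R$.
Then $\psi(vs)=vt\psi(s)=vs$, and $vs$ is the required element.
\end{proof}

\subsection{Moving a marking into the hull on one piece}

\begin{lemma}
\label{lem:OnePiece}
For every $I$ there are $K_0,N_0$ with the following property.
Let $W$ be a non-annular domain of $\Si$ and let $e\in\Mod(W)$.

\itm{a}
If $e$ has finite order, then there is a marking $\nu$ of $W$,
 moved by $e$ a distance at most $K_0$, for which the following holds.
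For every marking $\om$ of $W$ and every subgroup $D$ of index at most $I$
 in the centralizer of $e$ in $\Mod(W)$, the orbit $D\nu$ meets
 the $K_0$-hull of $\{e^i\om:|i|\leq N_0\}$.

\itm{b}
If $e$ is pseudo-Anosov, then there is a marking $\nu$ of $W$ for which the following holds.
For every marking $\om$ of $W$ and every subgroup $D\subset\langle e\rangle$
 of index at most $I$, the orbit $D\nu$ meets the $K_0$-hull of $\{e^i\om:|i|\leq N_0\}$.
\end{lemma}
\begin{proof}
There are finitely many topological types of $W$, so we may fix $W$.

\itm{a}
The group $\Mod(W)$ has finitely many conjugacy classes of elements of finite order
 \cite[Chapter~7]{FM}, and the statement is invariant under conjugation.
The centralizer $C_e$ of such an element is finitely generated:
 modulo $\langle e\rangle$ it has finite index in
 the mapping class group of the quotient orbifold \cite{MH}.
So $C_e$ has finitely many subgroups of index at most $I$.
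We may therefore fix $e$, $D$ and an arbitrary marking $\nu$,
 and look for constants independent of $\om$.
\smallskip

Let $N_0$ be at least the order of $e$, so that $A=\{e^i\om:|i|\leq N_0\}$ is $e$-invariant.
If $\nu'$ is a gate of $\nu$ for $A$, then $e\nu'$ is a gate of $e\nu$ for $A$.
Hence $d_Y(\nu',e\nu')$ is bounded for all $Y$.
By Theorem~\ref{thm:Known}b the class $e$ moves $\nu'$ a distance at most $\rho$,
 where $\rho$ does not depend on $\om$.
\smallskip

The markings moved by $e$ a distance at most $\rho$ form finitely many $C_e$-orbits.
Indeed, write such a marking as $z\nu_j$, where the $\nu_j$ represent
 the finitely many $\Mod(W)$-orbits of markings.
Then $z^{-1}ez$ lies in a finite set, and it determines the coset $C_ez$.
So these markings also form finitely many $D$-orbits,
 and all of them lie at a bounded distance from $D\nu$.
In particular, a point of $D\nu$ is at a bounded distance from $\nu'$,
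 which is in the $E$-hull of $A$.

\itm{b}
Let $\tau\geq 1/E$ be the stable translation length of $e$ on $\cg(W)$.
Join the two fixed points of $e$ at infinity by a $(1,O(1))$-quasigeodesic line $L$.
For $p\in\cg(W)$ let $t(p)$ be the parameter of a point of $L$ nearest to $p$.
We use the following standard properties of hyperbolic spaces,
 in which the errors depend only on $E$.
\bu
The function $t$ is coarsely 1-Lipschitz, and $t(e^kp)=t(p)+k\tau+O(1)$ for all $k$.
\bu
Along a geodesic $[p,q]$ the function $t$ stays within $O(1)$ of the interval
 between $t(p)$ and $t(q)$.
\bu
If $-t(p)$ and $t(q)$ exceed a suitable constant, then $[p,q]$ passes within $O(1)$ of $L(0)$.
\smallskip

Take a marking $\om_0$ whose base contains a vertex nearest to $L(0)$.
For a large constant $M$, to be chosen below, put $a_0=e^{-M}\om_0$ and $b_0=e^M\om_0$.
Let $\nu$ be a gate of $\om_0$ for $\{a_0,b_0\}$.
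Then $\pi_W(\nu)$ is within $O(1)$ of $L(0)$, with a bound independent of $M$.
\smallskip

Let $\om$ and $D$ be given.
We may replace $\om$ by $u^{-1}\om$ for $u\in D$, and so assume that $|t(\om)|\leq I\tau+O(1)$.
Put $N_0=M+I$, $a=e^{-N_0}\om$ and $b=e^{N_0}\om$.
Then
$$t(a),\,t(a_0)\leq -M/E+O(1),\qquad t(b),\,t(b_0)\geq M/E-O(1).\eqno(3)$$
We show that $\dist_Y(\nu,\{a,b\})$ is bounded for all $Y$.
For $Y=W$ this follows from the third property above.
Consequently there is $B$, independent of $M$, such that any set of diameter at most $E$
 lying within $E$ of both geodesics from $\pi_W(\nu)$ to $\pi_W(a)$ and to $\pi_W(b)$
 lies within $B$ of $L(0)$.
\smallskip

Let $Y\neq W$.
If $\bd Y$ is not within $B$ of $L(0)$, then Theorem~\ref{thm:Known}c gives
 $d_Y(\nu,a)\leq E$ or $d_Y(\nu,b)\leq E$, as required.
Suppose that $\bd Y$ is within $B$ of $L(0)$.
By (3) we can choose $M$, depending only on $B$ and $E$, so that the geodesics
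 from $\pi_W(a)$ to $\pi_W(a_0)$ and from $\pi_W(b)$ to $\pi_W(b_0)$
 stay further than $B+2E$ from $L(0)$.
Then Theorem~\ref{thm:Known}c gives $d_Y(a,a_0)\leq E$ and $d_Y(b,b_0)\leq E$.
Since $\dist_Y(\nu,\{a_0,b_0\})\leq E$, hyperbolicity bounds $\dist_Y(\nu,\{a,b\})$.
\end{proof}

\subsection{Assembling the pieces}
\noindent
\smallskip

In the next proposition it is essential that $x_0$ does not depend on $\om$.

\begin{proposition}
\label{prop:Assembling}
There are constants $K,N$, a finite set $\mathcal R$ of multicurves and
 a finite set $\mathcal P$ of mapping classes of their pieces such that,
 for every $f\in\Ga$, some $x_0\in\Ga$ has the following properties.

\itm{a}
The class $h=x_0^{-1}fx_0$ is \emph{standard}, which means that $R(h)\in\mathcal R$ and
 that $h|_W\in\mathcal P$ for each $h$-invariant periodic piece $W$ with $\xi(W)\geq 1$.

\itm{b}
For every marking $\om$ of $\Si$ there is $d\in C(f)\cap\Ga_0$ with
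 $dx_0\in H_K(\{f^i\om:|i|\leq N\})$.
\end{proposition}
\begin{proof}
Put $R=R(f)$ and $F=f^m$.
Choose a representative $W$ in each $f$-orbit of pieces with $\xi\geq 1$.
Let $\mathcal D_W$ be the group of elements of $C(f)\cap\Ga_R$ that are
 trivial on the pieces outside the orbit of $W$, and whose restriction to $W$
 satisfies the hypothesis on $u$ in Lemma~\ref{lem:Extending}.
Let $D_W$ be the restriction of $\mathcal D_W\cap\Ga_0$ to $W$, and let $e$ be the return map.
By that lemma $D_W$ has bounded index in the centralizer of $e$ if $W$ is periodic,
 and in $\langle e\rangle$ if $W$ is pseudo-Anosov.
Let $\nu_W$ be the marking that Lemma~\ref{lem:OnePiece} gives for $e$ and this bound.
On the rest of the orbit put $\nu_{f^jW}=f^j\nu_W$,
 where $j>0$ is less than the length of the orbit.
\smallskip

Similarly, choose a representative $\ga$ in each $f$-orbit in $R$, and
 a curve $c_\ga$ that crosses $\ga$ and misses the rest of $R$.
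Put $c_{f^j\ga}=f^jc_\ga$, where $j>0$ is less than the length of the orbit.
Theorem~\ref{thm:Known}g assembles all these choices into a marking $\nu$ of $\Si$.
Choose $x_0\in\Ga$ with $x_0\mu$ at a bounded distance from $\nu$.

\itm{a}
The marking $x_0^{-1}\nu$ lies in a fixed finite set, and its base contains $R(h)$.
Let $W$ be an $f$-invariant periodic piece with $\xi(W)\geq 1$.
By Theorem~\ref{thm:Known}b,g there are finitely many possibilities for $x_0^{-1}\nu_W$.
The restriction of $h$ to $x_0^{-1}W$ moves this marking a bounded distance,
 so there are finitely many possibilities for this restriction too.

\itm{b}
For each representative piece $W$, Lemma~\ref{lem:OnePiece} gives $u_W\in D_W$ such that
 $u_W\nu_W$ is in the $K_0$-hull of $\{e^i\om_W:|i|\leq N_0\}$.
Lift each $u_W$ to $\mathcal D_W\cap\Ga_0$, and let $d'$ be the product of these lifts.
\smallskip

For a representative curve $\ga$, let $T$ be the product of the twists around
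 all curves of its $f$-orbit.
Then $T^m\in C(f)\cap\Ga_0$.
This element is trivial on all pieces, acts on $d'c_\ga$ as $T_\ga^m$,
 and fixes the curves $d'c_{\ga'}$ for $\ga'$ in other orbits.
Multiply $d'$ by suitable powers of these elements.
By Theorem~\ref{thm:Known}a we obtain $d\in C(f)\cap\Ga_0\cap\Ga_R$ such that
 $d|_W=u_W$ for each representative $W$, and
 $d_Y(dc_\ga,\om)$ is bounded for the annulus $Y$ around each representative $\ga$.
\smallskip

Put $A=\{f^i\om:|i|\leq N\}$.
It suffices to bound $\dist_Y(d\nu,A)$ for all domains $Y$, when $N$ is a large enough constant.
There are three kinds of domains.
\smallskip

\emph{Case 1: $Y$ is a domain of a piece $f^jW$}, where $W$ is a representative
 whose orbit has length $r>j\geq 0$.
The projection of $d\nu$ to $Y$ is within $E$ of that of
$$d\nu_{f^jW}=df^j\nu_W=f^ju_W\nu_W.$$
This marking lies in the $K_0$-hull of the markings $f^{j+ri}\om_W$, $|i|\leq N_0$.
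Their projections to $Y$ are within $E$ of those of the markings $f^{j+ri}\om$,
 which belong to $A$ if $N\geq m(N_0+1)$.
\smallskip

\emph{Case 2: $Y$ is the annulus around $f^j\ga$}, where $\ga$ is a representative
 and $j\geq 0$ is less than the length of its orbit.
The projection of $d\nu$ is within $E$ of that of $dc_{f^j\ga}=f^jdc_\ga$.
The latter is at a bounded distance from the projection of $f^j\om\in A$.
\smallskip

\emph{Case 3: some $\ga\in R$ cuts $Y$.}
If $\ga$ borders a pseudo-Anosov piece, let $U$ be this piece.
Otherwise let $U$ be the annulus around $\ga$.
We claim that
$$d_U(F^{-M}\om,F^M\om)>2E\eqno(4)$$
 for a large enough constant $M$.
For a pseudo-Anosov piece this is Theorem~\ref{thm:Known}f.
For the annulus, $F$ acts as $T_\ga^k$ with $k\neq 0$ on all the curves $T_\ga^jc_\ga$.
Their projections are $E$-dense in $\cg(U)$, so (4) follows from Theorem~\ref{thm:Known}a.
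Take $N\geq mM$.
\smallskip

Since $\ga$ cuts $Y$, either $U$ is a proper domain of $Y$ or $U,Y$ overlap.
In the first case $[A]_Y$ passes within $E$ of $\pi_Y(\bd U)$ by (4) and Theorem~\ref{thm:Known}c.
In the second case (4) shows that one of the markings $\om'=F^{\pm M}\om$ has $d_U(\om',\bd Y)>E$.
Then $d_Y(\om',\bd U)\leq E$ by Theorem~\ref{thm:Known}d.
In both cases $\dist_Y(d\nu,A)$ is bounded, because $\bd U\subset R$ lies in the base of $d\nu$.
\end{proof}

From now on orbit hulls are taken with these parameters $K,N$.

\begin{corollary}
\label{cor:Common}
Let $f,g\in\Ga$ and $f'=gfg^{-1}$.
Then there are $x\in\oh(f)$, $y\in\oh(f')$ and a standard class $h$ such that
$$x^{-1}fx=y^{-1}f'y=h\quad\mbox{and}\quad x^{-1}g^{-1}y\in C(h)\cap\Ga_0.$$
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:Assembling} to $f$, first with $\om=\mu$ and then with $\om=g^{-1}\mu$.
We get $d_1,d_2\in C(f)\cap\Ga_0$ such that $x=d_1x_0$ lies in $\oh(f)$ and
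 $d_2x_0$ lies in $H_K(\{f^ig^{-1}:|i|\leq N\})$.
Translating the second hull by $g$, we see that $y=gd_2x_0$ lies in $\oh(f')$.
Both conjugates in the statement equal $h=x_0^{-1}fx_0$.
Finally, $x^{-1}g^{-1}y=x_0^{-1}d_1^{-1}d_2x_0$ and $\Ga_0$ is normal.
\end{proof}

\section{Describing centralizers after forgetting the strands}
\label{sect:Forgetting}

We now require in addition that $\ph(\Ga_0)$ acts trivially on
 $H_1(S^\circ;\Z/\ell)$, where $\ell=3\cdot n!$.
In particular, the elements of $\ph(\Ga_0)$ have level 3.

\begin{definition}
\label{def:TestPair}
A \emph{test pair} consists of a finitely generated subgroup $G\subset\PMod(\Si)$ and
 a subgroup $\La\subset\ph(G)$ whose membership problem in $Q$ is solvable in polynomial time.
The pair \emph{fits} $h\in\Ga$ if $G\subset C(h)$ and $\ph(C(h)\cap\Ga_0)\subset\La$.
\ed
\end{definition}

\begin{proposition}
\label{prop:TestPairs}
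There is a finite family of test pairs such that
 every standard class $h\in\ker\ph$ is fitted by one of them.
\end{proposition}

If $S$ is a sphere, a disk or an annulus, then $Q$ is trivial and we take $G,\La$ trivial.
The other cases are Lemmas~\ref{lem:Hyperbolic} and \ref{lem:Torus}.
Call a curve of $R(h)$ \emph{visible} if it bounds
 neither a disk nor a once punctured disk in $S^\circ$.
We shall use the fact that a pseudo-Anosov class generates a subgroup
 of finite index in its centralizer \cite{Iva}.

\subsection{Surfaces of negative Euler characteristic}

\begin{lemma}
\label{lem:Hyperbolic}
Proposition~\ref{prop:TestPairs} holds if $\chi(S)<0$.
\end{lemma}
\begin{proof}
Let $h\in\ker\ph$ be standard and $R=R(h)$.
The isotopy classes in $S^\circ$ of the visible curves form a multicurve $\bar R$.
The visible curves themselves cut $S^\circ$ into annuli between parallel curves
 and copies of the pieces $X$ of $\bar R$.
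The disks and once punctured disks bounded by the other curves of $R$ are nested or disjoint.
So each $X$ contains exactly one piece $W_X$ of $R$ lying outside all of them.
As a punctured surface, $X$ is obtained from $W_X$ by filling in some punctures, and $\chi(X)<0$.
\smallskip

Represent $h$ by a homeomorphism preserving $R$.
On $S^\circ$ it is isotopic to the identity,
 so it preserves the isotopy class of each co-oriented visible curve.
The parallel curves in one class are linearly ordered by a co-orientation.
Hence $h$ preserves each visible curve and its sides, and therefore each $X$ and each $W_X$.
The class induced on $X$ is the restriction of $\ph(h)=1$, so it is trivial.
\smallskip

Suppose that $W_X$ is periodic.
Realize $h|_{W_X}$ by a homeomorphism of finite order \cite[Chapter~7]{FM} and extend it to $X$.
The extension has finite order and is isotopic to the identity.
Since $\chi(X)<0$, it is the identity.
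So $h$ fixes every curve in $W_X$.
\smallskip

For each $X$ with periodic $W_X$, choose finitely many curves in $W_X$
 whose twists generate $\PMod(X)$.
Let $G$ be generated by the twists around these curves and around the visible curves.
All these curves are fixed by $h$, so $G\subset C(h)$.
\smallskip

For each $X$ with pseudo-Anosov $W_X$ and $\xi(X)\geq 1$, choose finitely many curves filling $X$.
Let $\La$ consist of the classes of level 3 in $Q$
 that fix each of these curves and each curve of $\bar R$.
A class fixes a curve if and only if it commutes with the twist around it.
So membership in $\La$ is tested by a computation in a finite group
 and boundedly many instances of the word problem.
\smallskip

Let $q\in\La$.
By Ivanov's theorem $q$ preserves all pieces of $\bar R$ and all sides of its curves.
If $W_X$ is pseudo-Anosov, then $q|_X$ has finite order, hence is trivial.
The analogue of (2) for $\bar R\subset S^\circ$ now shows that $q\in\ph(G)$.
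So $(G,\La)$ is a test pair.
\smallskip

Let $d\in C(h)\cap\Ga_0$.
It preserves $R$, so it fixes all curves and pieces of $R$.
Hence $\ph(d)$ fixes all curves of $\bar R$.
If $W_X$ is pseudo-Anosov, then a positive power of $d|_{W_X}$ is a power of $h|_{W_X}$.
Filling in the punctures, we find that $\ph(d)|_X$ has finite order,
 so it is trivial by Ivanov's theorem.
Thus $\ph(d)\in\La$, and the pair fits $h$.
\smallskip

The pair was built only from $R\in\mathcal R$ and the set of its periodic pieces.
So finitely many pairs suffice.
\end{proof}

\subsection{The torus}
\noindent
\smallskip

On the torus a braid can permute parallel curves cyclically,
 and it can act on a piece of genus 1 as a translation.
In return, the group $Q=\mathrm{SL}_2(\Z)$ is virtually free.

\begin{lemma}
\label{lem:Torus}
Proposition~\ref{prop:TestPairs} holds if $S$ is the torus.
\end{lemma}
\begin{proof}
Membership in a fixed finitely generated subgroup of a virtually free group
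 is decidable in polynomial time: pass to a free subgroup of finite index
 and read reduced words in a Stallings graph.
So $(G,\ph(G))$ is a test pair for every finitely generated $G\subset\PMod(\Si)$.
Let $h\in\ker\ph$ be standard, $R=R(h)$ and $d\in C(h)\cap\Ga_0$.
\smallskip

Suppose that $R$ has $k\geq 1$ visible curves.
They are parallel to one curve $\bar\ga$ of the torus, and $k\leq n$.
The product $T$ of their twists commutes with $h$, and $\ph(T)=T_{\bar\ga}^k$.
The matrix $\ph(d)$ fixes $\bar\ga$ and is the identity modulo $\ell$,
 so it is a power of $T_{\bar\ga}^\ell$.
Since $k$ divides $\ell$, we can take $G=\langle T\rangle$.
\smallskip

If no curve is visible, then $R$ has exactly one piece $W$ of genus 1,
 and the other pieces lie in disks.
So $W$ is $h$-invariant, and $\ph(d)$ is obtained from $d|_W$ by filling in all punctures.
If $W$ is pseudo-Anosov, then a positive power of $\ph(d)$ is a power of $\ph(h)=1$.
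Having level 3, the class $\ph(d)$ is trivial, and we take $G$ trivial.
\smallskip

If $W$ is periodic, the centralizer of $h|_W$ in $\PMod(W)$ is finitely generated,
 as in the proof of Lemma~\ref{lem:OnePiece}a, and contains $d|_W$.
Extend its generators by Lemma~\ref{lem:Extending}, and let $G$ be generated by the extensions.
Then $G\subset C(h)$ and $\ph(d)\in\ph(G)$.
The extensions are products of twists around curves of $W$ and of $R$.
The action of $h$ on these twists by conjugation is determined by
 $h|_W\in\mathcal P$ and the permutation of $R$.
So one group $G$ serves for all $h$ with the same $R$, restriction and permutation,
 and finitely many groups suffice.
\end{proof}

\section{Recognizing braids up to conjugacy}
\label{sect:Recognizing}

\subsection{Recognizing conjugacy in the kernel of the forgetful map}
\noindent
\smallskip

\noindent
{\bf Proof of Theorem~\ref{thm:Criterion}.}
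Take $\Ga_0$ as in Section~\ref{sect:Forgetting}, the parameters $K,N$ from
 Proposition~\ref{prop:Assembling}, and the pairs $(G_i,\La_i)$ from Proposition~\ref{prop:TestPairs}.
\smallskip

Suppose that $(*)$ holds for some $x,y\in\Ga$, not necessarily in the orbit hulls.
Put $h=x^{-1}fx$.
Choose $v\in G_i$ with $\ph(v)=\ph(x^{-1}y)$, and put $g=yv^{-1}x^{-1}$.
Then $\ph(g)=1$ and
$$gfg^{-1}=yv^{-1}hvy^{-1}=yhy^{-1}=f'.$$

Conversely, let $f'=gfg^{-1}$ and $\ph(g)=1$.
Take $x,y,h$ from Corollary~\ref{cor:Common}.
The class $h$ is standard and lies in $\ker\ph$, so some pair $(G_i,\La_i)$ fits it.
Then $G_i\subset C(h)$, and
 $\ph(x^{-1}y)=\ph(x^{-1}g^{-1}y)$ lies in $\ph(C(h)\cap\Ga_0)\subset\La_i$.
\qed

\begin{corollary}
\label{cor:Kernel}
Let $\xi(\Si)\geq 2$, and let $f,f'\in\ker\ph$ be given by words in the generators of $\Ga$.
One can decide in polynomial time whether $f,f'$ are conjugate by an element of $\ker\ph$,
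 and whether they are conjugate by an element of $\ker\ph\cap\PMod(\Si)$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:Listing} we can compute lists covering $\oh(f)$ and $\oh(f')$.
Check $(*)$ for all $x$ in the first list, all $y$ in the second list and all $i$.
Each check consists of boundedly many instances of the word problem and one membership test.
Extra elements in the lists do no harm, since $(*)$ implies conjugacy for arbitrary $x,y$.
\smallskip

For the second question, add to $(*)$ the condition $x^{-1}y\in\PMod(\Si)$.
The groups $\Ga_0$ and $G_i$ lie in $\PMod(\Si)$.
So, in both halves of the proof above, this condition is equivalent to $g\in\PMod(\Si)$.
\end{proof}

\subsection{Recognizing braids and their closures}
\noindent
\smallskip

\noindent
{\bf Proof of Theorem~\ref{thm:Polynomial}.}
We give the proof for $B_n(S)$.
For the pure braid group, allow only pure conjugating elements throughout.
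Put $f=\kappa(\al)$ and $f'=\kappa(\be)$.
If $\xi(\Si)\geq 2$, then Corollary~\ref{cor:Kernel} decides
 whether $f,f'$ are conjugate in $\ker\ph=B_n(S)/Z$.
If $\xi(\Si)\leq 1$, this group is finitely generated and virtually free, possibly finite.
Its conjugacy problem is then solvable in polynomial time, as in any hyperbolic group \cite{EH}.
If $\chi(S)<0$, then $Z$ is trivial and we are done.
\smallskip

Let $S$ be a disk, an annulus or a torus.
Then $Z$ is generated by the braids traced by rotations of $S$,
 and there is a homomorphism $\theta$ from $B_n(S)$ to $\Z$ or $\Z^2$ that is injective on $Z$.
For the disk, take the exponent sum.
For the annulus and the torus, take the total homology class of the strands in $H_1(S)$.
If $g\al g^{-1}=\be z$ with $z\in Z$, then $\theta(z)=\theta(\al)-\theta(\be)$.
So $\al,\be$ are conjugate if and only if $\theta(\al)=\theta(\be)$ and
 $f,f'$ are conjugate in $\ker\ph$.
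\smallskip

Let $S$ be the sphere, so that $\ker\ph=\Ga$.
For $n\leq 4$ the group $B_n(S)$ is hyperbolic, so let $n\geq 5$.
The group $Z$ has order 2 and is a direct factor of the pure braid group \cite{GG}.
Hence $B_n(S)$ has a normal subgroup $B'$ of finite index with $B'\cap Z=1$.
A braid is trivial if and only if it is trivial in both $\Ga$ and $B_n(S)/B'$,
 which solves the word problem in polynomial time.
Choose $\Ga_0$ inside $\kappa(B')$, and compute lists covering $\oh(f)$ and $\oh(f')$.
For all $x,y$ from these lists, lift the word $yx^{-1}$ to a braid word
 and test whether it conjugates $\al$ to $\be$.
\smallskip

It remains to see that one of the tests succeeds when $\be=g\al g^{-1}$.
Corollary~\ref{cor:Common} gives $x,y$ such that $yx^{-1}=\kappa(gb)$,
 where $b\in B'$ and $\kappa(b)\in C(f)\cap\Ga_0$.
The commutator of $b$ and $\al$ lies in $B'\cap Z=1$.
So $gb$ conjugates $\al$ to $\be$.
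The other lift of $yx^{-1}$ does too, since $Z$ is central.
\qed
\medskip

A braid in $B_n(S)$ closes up to a link in $S\times S^1$.
For a closed orientable surface of positive genus, Grant and Sienicka \cite{GrS} proved that
 two braids have isotopic closures exactly when they are conjugate.
So Theorem~\ref{thm:Polynomial} has the following topological form.

\begin{corollary}
Fix a closed orientable surface $S$ of positive genus and a number $n$ of strands.
Whether the closures of two braids in $B_n(S)$ are isotopic in $S\times S^1$
 can be decided in time polynomial in the lengths of the braids.
\qed
\end{corollary}

\end{document}
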